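\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{titlesec}
\titleformat{\subsection}[runin]{\normalfont\normalsize\bfseries}{\thesubsection}{.5em}{}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{deff}{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\mH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\tr}{tr}

\title{The classification of Dunkl connections in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

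\begin{abstract}
We show that every irreducible Dunkl connection with positive weights on \(\C^n\), \(n\geq 272\), is a pull-back of a Lauricella connection. Apart from finitely many combinatorial types, the same holds for all \(n\geq4\). On \(\C^3\) we construct two Dunkl arrangements that are not restrictions of reflection arrangements.
\end{abstract}

\section{Introduction}

Dunkl connections are the input of the theory of Couwenberg--Heckman--Looijenga \cite{CHL}, which builds spherical, flat and complex hyperbolic structures on complements of hyperplane arrangements. The examples that feed this theory are the Lauricella connections of Deligne--Mostow and the connections attached to finite reflection groups, together with their restrictions to intersections of mirrors. The reach of the theory therefore depends on what other Dunkl connections exist.

On \(\C^2\) they are abundant. De Borbon and Panov \cite{dBP22} showed that every stable weighted configuration of lines carries one, and that for four or more lines the general one has no non-zero flat Hermitian form. In higher dimensions they expect the opposite of abundance, and they pose the classification as a problem in \cite{dBP24}. It is stated there in terms of equality in a Miyaoka--Yau inequality. By \cite{dBP25,dBP26} it is also the classification of polyhedral K\"ahler metrics on projective space with cone angles less than \(2\pi\) along hyperplanes. The real case is the classification of Veselov's Euclidean \(\vee\)-systems \cite{FV08,SV}. The closest earlier results concern real arrangements in dimension three: those with equal weights \cite{Pan,dBPV} and those with at most \(27\) hyperplanes \cite{dBPV}.

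Here we treat complex arrangements with arbitrary positive weights, and we assume no symmetry. We solve the problem completely in all large dimensions, and up to finitely many combinatorial types in all dimensions \(n\geq4\). We also show that in dimension three reflection groups do not account for every example.

\subsection{Main result.}
Let \(\mH\) be a finite set of hyperplanes \(H=\{\ell_H=0\}\) in \(\C^n\), and give them weights \(a_H>0\). Fix a positive definite Hermitian inner product and write \(P_H\) for the orthogonal projection onto the line \(H^\perp\).

\begin{deff}[\cite{CHL}]
The connection
\[
\nabla=d-\sum_{H\in\mH}a_H P_H\,\frac{d\ell_H}{\ell_H}
\]
is \emph{Dunkl} if it is flat. It is \emph{irreducible} if the lines \(H^\perp\) span \(\C^n\) and cannot be split into two non-empty mutually orthogonal sets.
\end{deff}

The classical examples are as follows. Take an integer \(r\geq1\), numbers \(\mu_1,\dots,\mu_n>0\) and a real number \(\nu\) with \(\mu_i+\nu\geq0\) for all \(i\). If \(r=1\) we require \(\nu>0\). Consider the hyperplanes
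\begin{equation}\label{eq:monomial}
\begin{aligned}
&\{z_i=\zeta z_j\},\ \zeta^r=1, &&\text{with weight }\mu_i+\mu_j,\\
&\{z_i=0\}, &&\text{with weight }r(\mu_i+\nu),
\end{aligned}
\end{equation}
and omit those of weight zero. They define a Dunkl connection for the inner product \(\sum\mu_i|z_i|^2\) if \(r\geq2\), and for \(\sum\mu_i|z_i|^2-|\sum\mu_iz_i|^2/(\nu+\sum\mu_i)\) if \(r=1\). For \(r=1\) this is the Lauricella connection. In general it is the pull-back under \(z\mapsto(z_1^r,\dots,z_n^r)\) of the Lauricella connection with parameters \(\nu+1-1/r,\mu_1,\dots,\mu_n\); see \cite{CHL} and also \cite{AF}. We call a connection \emph{monomial} if it has this form in some linear coordinates.

\begin{theorem}\label{thm:main}
There is a constant \(N_0\) with the following property. An irreducible Dunkl connection on \(\C^n\) is monomial in each of these two cases:
\begin{itemize}
\item[(i)] \(n\geq272\);
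\item[(ii)] \(n\geq4\) and \(|\mH|>N_0\).
\end{itemize}
In particular, over all dimensions \(n\geq4\) together, the non-monomial ones have only finitely many intersection lattices.
\end{theorem}

This parallels the Shephard--Todd list of reflection groups, which has one infinite series and finitely many exceptions. The arrangements of all known real \(\vee\)-systems of rank at least three are restrictions of Coxeter arrangements \cite{FV18}. One might therefore guess that every exception comes from the Shephard--Todd list. Our second result shows that this fails in dimension three.

\begin{theorem}\label{thm:exotic}
There are arrangements of \(13\) and of \(15\) planes in \(\C^3\), each carrying a two-dimensional cone of irreducible Dunkl connections, that are not linearly equivalent to any reflection arrangement or to any restriction of one.
\end{theorem}

Theorem \ref{thm:main} has the following metric form, proved in Appendix \ref{sec:app}.

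\begin{corollary}\label{cor:PK}
Suppose that a polyhedral K\"ahler metric on \(\CP^{n-1}\) is singular along a hyperplane arrangement \(\mH\), with cone angles \(2\pi(1-a_H)<2\pi\). If \textup{(i)} or \textup{(ii)} holds, then the hyperplanes and the numbers \(a_H\) are given by \eqref{eq:monomial}.
\end{corollary}

\begin{remark}
We make no claim that \(272\) is sharp; the root system \(E_8\) shows that it cannot be lowered below \(9\). Our constant \(N_0\) is not effective, and we do not list the exceptions. We leave open whether (ii) holds for \(n=3\).
\end{remark}

\begin{proof}[Sketch proof of Theorem \ref{thm:main}]
Call the lines \(H^\perp\) \emph{roots}. Flatness implies that the span of two non-orthogonal roots contains a third root. On the other hand, the inequality of \cite{dBP24} implies that a fraction less than \(4/n\) of all pairs of roots are non-orthogonal. We play these two facts against each other.

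For (i), they show that no root can be non-orthogonal to \(16\) pairwise orthogonal roots. We then find \(23\) pairwise orthogonal roots in a suitable general position. If some root were non-orthogonal to three of them, taking third roots would produce one that is non-orthogonal to \(16\). So the bound improves from \(15\) to \(2\). This yields a large subsystem of type \(A\), around which the whole arrangement can be reconstructed.

For (ii), we take a sequence of counterexamples and study the subspaces on which a positive proportion of the roots concentrate. They turn out to be two-dimensional, and they intersect in the axes of an orthogonal basis. Every root has at most two non-zero coordinates in this basis.
\end{proof}

Closure under third roots is the idea behind the star-closed line systems of Cameron--Goethals--Seidel--Shult \cite{CGSS}, where the angles are fixed. Here neither the angles nor the number of roots in a plane are controlled. The tension between collinear triples and dimension is familiar from quantitative Sylvester--Gallai theorems \cite{DSW}.

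\subsection{Outline.}
In Section \ref{sec:roots} we translate flatness into properties of roots. In Section \ref{sec:recognition} we give two criteria for a connection to be monomial. Parts (i) and (ii) of Theorem \ref{thm:main} are proved in Sections \ref{sec:high} and \ref{sec:large}, and Theorem \ref{thm:exotic} in Section \ref{sec:exotic}. Appendix \ref{sec:app} proves the inequality from \cite{dBP24} in the form that we use.

\section{Roots}\label{sec:roots}
This section collects the consequences of flatness on which everything else rests. The main ones are Lemma \ref{lem:string} and Proposition \ref{prop:count}.

\subsection{The Dunkl condition.}
Let \(R\) be the set of roots in \(V=\C^n\). We denote a root by any vector that spans it, and write \(a_x\) and \(P_x\) for its weight and its projection. We write \(x\sim y\) if \(\la x,y\ra\neq0\). From now on a \emph{plane} is a two-dimensional subspace \(L\), and \(|L|\) is the number of roots in it. A plane is \emph{long} if \(|L|\geq3\).

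By \cite[Proposition 2.3]{CHL}, \(\nabla\) is flat if and only if for each plane \(L\) the operator \(\sum_{x\in L}a_xP_x\) commutes with each of its terms. This amounts to two conditions:
\begin{itemize}
\item[(D1)] if \(|L|=2\), then the two roots in \(L\) are orthogonal;
\item[(D2)] if \(L\) is long, then \(\sum_{x\in L}a_xP_x\) is a scalar on \(L\).
\end{itemize}
Both are inherited by the set of roots lying in a given subspace. Until Section \ref{sec:exotic} we assume that \(R\) satisfies them and is irreducible, so that the graph \((R,\sim)\) is connected.

By (D1), if \(x\sim y\) are distinct roots, then \(x+\tau y\) is a root for some \(\tau\neq0\). We call any such root a \emph{third root} of \(x\) and \(y\).

Let \(k_x\) be the number of long planes through \(x\). Let \(w_x\) be the total weight of the roots \(y\) that span with \(x\) a plane containing no other root.

\begin{lemma}\label{lem:weights}
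We have \(\sum_xa_xP_x=a_0\Id\) for some \(a_0>0\), and for every root \(x\)
\begin{equation}\label{eq:weights}
(k_x-1)a_x+w_x=(n-2)a_0 .
\end{equation}
\end{lemma}

\begin{proof}
Grouping the roots by planes through \(x\) shows that the Hermitian operator \(\sum a_yP_y\) commutes with \(P_x\). So every root is an eigenvector. Non-orthogonal roots have the same eigenvalue, so the operator is a scalar. Hence
\[
\sum_ya_y\bigl(1-2\tr(P_xP_y)\bigr)=(n-2)a_0 .
\]
The term \(y=x\) equals \(-a_x\). By (D2) the other roots of a long plane through \(x\) contribute \(a_x\) together. By (D1) the remaining roots contribute \(w_x\).
\end{proof}

\subsection{Strings.}
Let \(N(x)=\{y\in R: y\sim x\}\) and \(d(x)=|N(x)|\). For \(y\in N(x)\setminus\{x\}\), the \emph{\(x\)-string} through \(y\) is the set of roots of the form \(y+\tau x\), \(\tau\in\C\), that are not orthogonal to \(x\). The \(x\)-strings partition \(N(x)\setminus\{x\}\).

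\begin{lemma}\label{lem:string}
Every \(x\)-string has at least two elements. If \(v\sim x\), then at most one element of each \(x\)-string is orthogonal to \(v\). In particular, for roots \(v\sim x\) we have \(|N(x)\cap N(v)|\geq d(x)/2\).
\end{lemma}

\begin{proof}
The plane \(L\) of the string is long by (D1). By (D2), the components of the vectors \(a_yP_yx\), \(y\in L\), orthogonal to \(x\) add up to zero. The non-zero ones are those with \(y\) in the string, so there are at least two. A vector orthogonal to two roots of \(L\) is orthogonal to \(x\), which gives the rest.
\end{proof}

\begin{lemma}\label{lem:diameter}
For any two roots there is a root that is orthogonal to neither.
\end{lemma}

\begin{proof}
Otherwise the graph contains a path \(x\sim y\sim z\sim w\) whose ends are at distance three. But a third root of \(y\) and \(z\) is orthogonal neither to \(x\) nor to \(w\).
\end{proof}

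\begin{lemma}\label{lem:three}
Suppose that a plane contains exactly three roots \(r_{ij}=f_i-f_j\), \(1\leq i<j\leq3\), with weights \(a_{ij}\). Then \(t_i=\la f_i-f_j,f_i-f_k\ra\) is real and positive for \(\{i,j,k\}=\{1,2,3\}\). The weights \(a_{ij}\) are proportional to \(1/t_i+1/t_j\).
\end{lemma}

\begin{proof}
Put \(\alpha_{ij}=a_{ij}/|r_{ij}|^2\). Apply the operator in (D2) to \(r_{12}\) and take the coefficient of \(r_{23}\) in the basis \(r_{12},r_{23}\). This gives
\[
\alpha_{13}\la r_{12},r_{13}\ra=\alpha_{23}\la r_{21},r_{23}\ra .
\]
The two inner products add up to \(|r_{12}|^2\), so both are positive. By symmetry, \(\alpha_{ij}\) is proportional to \(t_k\). Thus \(a_{ij}\) is proportional to \(t_k(t_i+t_j)=t_1t_2t_3(1/t_i+1/t_j)\).
\end{proof}

\subsection{Counting non-orthogonal pairs.}
The next inequality is the case of unit weights of the inequality of de Borbon and Panov \cite{dBP24,dBP26}. See Appendix \ref{sec:app} for the proof.

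\begin{proposition}\label{prop:count}
Summing over the long planes, we have
\begin{equation}\label{eq:count}
\sum_L|L|\,(|L|-2)\leq\frac{2|R|^2}{n}-2|R| .
\end{equation}
\end{proposition}

For a long plane \(|L|-1\leq2(|L|-2)\). Also \(\sum_xd(x)\leq|R|+\sum_L|L|(|L|-1)\) by (D1). Therefore
\begin{equation}\label{eq:density}
\sum_{x\in R}d(x)<\frac{4|R|^2}{n} .
\end{equation}

\section{Recognizing monomial connections}\label{sec:recognition}
The main result of this section is Proposition \ref{prop:braid}. It says that a subsystem of type \(A\) which every root meets in a small way determines the whole system.

\subsection{Orthogonal frames.}
We begin with a simpler criterion. Its first step is the usual way in which a group arises from a Dowling geometry \cite{Dow}.

\begin{proposition}\label{prop:frame}
Suppose that \(n\geq3\) and that every root has at most two non-zero coordinates in some orthogonal basis \(\eps_1,\dots,\eps_n\). Then \(\nabla\) is monomial.
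\end{proposition}

\begin{proof}
Let \(M_{ij}\) be the set of \(\zeta\neq0\) such that \(\eps_i-\zeta\eps_j\) is a root. Take distinct \(i,j,k\), and let \(\zeta\in M_{ij}\) and \(\zeta'\in M_{jk}\). The corresponding roots are not orthogonal, and their only possible third root is \(\eps_i-\zeta\zeta'\eps_k\). Hence \(M_{ij}M_{jk}\subset M_{ik}\).

By irreducibility all the \(M_{ij}\) are then non-empty. Rescale the basis so that \(1\in M_{1j}\) for all \(j\). Then every \(M_{ij}\) contains \(1\), so they all coincide with one finite set closed under multiplication. This set is the group of \(r\)-th roots of unity for some \(r\). If \(r=1\), then some \(\eps_i\) is a root, because the roots span \(V\). Its string through \(\eps_i-\eps_j\) then has one element, contrary to Lemma \ref{lem:string}. So \(r\geq2\).

Put \(\mu_i=|\eps_i|^{-2}\). By Lemma \ref{lem:three}, the weight of \(\eps_i-\zeta\eps_j\) divided by \(\mu_i+\mu_j\) is the same for the three roots of each plane considered above. It is therefore constant, and we rescale the inner product to make it \(1\). Let \(b_i\) be the weight of \(\eps_i\), with \(b_i=0\) if \(\eps_i\) is not a root. Since
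\[
\sum_{\zeta^r=1}(\mu_i+\mu_j)P_{\eps_i-\zeta\eps_j}=r\mu_jP_{\eps_i}+r\mu_iP_{\eps_j},
\]
conditions (D1) and (D2) on the span of \(\eps_i,\eps_j\) read \(b_i+r\mu_j=b_j+r\mu_i\). Thus \(b_i=r(\mu_i+\nu)\) for a constant \(\nu\). In the coordinates \(z_i=\la\cdot,\eps_i\ra\) we obtain \eqref{eq:monomial}.
\end{proof}

\subsection{Subsystems of type \(A\).}

\begin{proposition}\label{prop:braid}
Let \(f_j\), \(j\in I\), be at least seven linearly independent vectors whose differences \(r_{jk}=f_j-f_k\) are roots. Suppose that:
\begin{itemize}
\item[(a)] there are \(t_j>0\) with \(|\sum c_jf_j|^2=\sum t_j|c_j|^2\) whenever \(\sum c_j=0\);
\item[(b)] for each root \(x\) there is a set of at most two indices such that \(x\perp r_{jk}\) for all \(j,k\) outside it.
\end{itemize}
Then \(\nabla\) is monomial.
\end{proposition}

We first set up coordinates. Let \(U\) be the span of the \(r_{jk}\), let \(M=\sum1/t_j\), and put \(g_j=f_j-M^{-1}\sum_kf_k/t_k\in U\). Then
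\[
r_{jk}=g_j-g_k,\qquad \la g_j,g_k\ra=t_j\delta_{jk}-1/M ,
\]
and the only linear relation among the \(g_j\) is \(\sum g_j/t_j=0\). Since \(\la\sum p_lg_l,r_{jk}\ra=t_jp_j-t_kp_k\), condition (b) says that every root can be written as
\begin{equation}\label{eq:type}
x=\sum_{j\in J(x)}p_jg_j+w,\qquad p_j\neq0,\quad w\in U^\perp,\quad |J(x)|\leq2 .
\end{equation}
We call \(|J(x)|\) the \emph{type} of \(x\). Any six of the \(g_j\) are independent. So the expression \eqref{eq:type} is unique, and that of a third root is obtained by combining the expressions of the first two.

Put \(\hat x=(w,\sum p_j)\in U^\perp\oplus\C\). On this space consider the Hermitian form
\[
B\bigl((w,s),(w',s')\bigr)=\la w,w'\ra-s\bar s'/M ,
\]
which has exactly one negative direction and is non-degenerate. If \(J(x)\) and \(J(y)\) are disjoint, then \(\la x,y\ra=B(\hat x,\hat y)\).

\begin{lemma}\label{lem:null}
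If \(x\) has type \(2\) and \(y\) has type \(1\) or \(2\), then \(B(\hat x,\hat y)=0\).
\end{lemma}

\begin{proof}
Write \(x=pg_j+qg_k+w\) and take \(l\notin\{j,k\}\). Then \(x\sim r_{lj}\). A third root \(x+\tau r_{lj}\) has type at most \(2\), so it is \(pg_l+qg_k+w\). Repeating this, we can make \(J(x)\) disjoint from \(J(y)\) without changing \(\hat x\). Then \(x\perp y\), since a third root would have type at least \(3\).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:braid}]
By Lemma \ref{lem:null}, the vectors \(\hat x\) for \(x\) of type \(2\) span a totally isotropic subspace for \(B\). Its dimension is \(0\) or \(1\).

\emph{Case 1: the dimension is \(1\).} The subspace is spanned by a vector \((w_0,1)\) with \(|w_0|^2=1/M\). The vectors \(\eps_j=g_j+w_0\) are pairwise orthogonal. Let \(V'\) be the orthogonal complement of their span.

A root of type \(2\) has the form \(p\eps_j+q\eps_k\). By Lemma \ref{lem:null}, a root of type \(1\) has the form \(\eps_j+v\) with \(v\in V'\). A root \(z\) of type \(0\) lies in \(V'\). Indeed, otherwise \(z\sim w_0\), so \(z\) is not orthogonal to a root \(p\eps_j+q\eps_k\) of type \(2\) with \(p+q\neq0\). Their third root has type \(2\), which puts \(z\) in the span of \(\eps_j,\eps_k\). That span contains no non-zero vector of \(U^\perp\).

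Let \(\Omega\) be the set of non-zero \(v\in V'\) such that \(\eps_j+v\) is a root for some \(j\). Then \(\eps_l+v\) is a root for every \(l\), because a third root of \(\eps_j+v\) and \(r_{lj}\) cannot have type \(2\). Suppose that \(v,v'\in\Omega\) are not orthogonal and take \(j\neq l\). A third root of \(\eps_j+v\) and \(\eps_l+v'\) has type \(2\), so \(v\) and \(v'\) are proportional. Thus \(\Omega\) lies on pairwise orthogonal lines. Choose a vector \(\eps'_i\) on each.

If a root \(z\) of type \(0\) is not orthogonal to some \(v\in\Omega\), then there is a root \(\eps_j+v+\tau z\) with \(\tau\neq0\). So \(v+\tau z\in\Omega\cup\{0\}\), and \(z\) is a combination of at most two of the \(\eps'_i\). The remaining roots of type \(0\) are orthogonal to all the roots described so far, and by irreducibility there are none. Hence the \(\eps_j\) and \(\eps'_i\) form an orthogonal basis to which Proposition \ref{prop:frame} applies.

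\emph{Case 2: the dimension is \(0\).} Now the only roots of type \(2\) are the \(r_{jk}\). Let \(\Omega\) be the set of \(w\in U^\perp\) such that \(g_j+w\) is a root for some \(j\). As before, it is then a root for every \(j\).

Take \(w\neq w'\) in \(\Omega\) and \(j\neq l\). No combination of \(g_j+w\) and \(g_l+w'\) is proportional to \(r_{jl}\), so these roots have no third root and are orthogonal. This means that
\begin{equation}\label{eq:ww}
\la w,w'\ra=1/M .
\end{equation}
It follows that \(\la g_j+w,g_j+w'\ra=t_j\neq0\), so these two roots do have a third root. Suppose it is \(g_j+w''\) with \(w''=\alpha w+(1-\alpha)w'\) and \(\alpha\neq0,1\). Applying \eqref{eq:ww} to the pairs \(w'',w\) and \(w'',w'\) gives \(|w|^2=|w'|^2=1/M\). Then \(|w-w'|^2=0\), which is false. Therefore \(w-w'\) is a root.

Conversely, if a root \(z\) of type \(0\) is not orthogonal to some \(w\in\Omega\), then \(w+\tau z\in\Omega\) for some \(\tau\neq0\). Irreducibility again excludes other roots of type \(0\). So the roots are exactly the differences of the points \(g_j\) and \(-w\), for \(j\in I\) and \(w\in\Omega\).

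The plane of \(g_j+w\) and \(g_l+w\) contains exactly three roots. Lemma \ref{lem:three} gives \(t_w:=|w|^2-1/M>0\). By \eqref{eq:ww}, if \(\sum c_j+\sum c_w=0\) then
\[
\Bigl|\sum c_jg_j-\sum c_ww\Bigr|^2=\sum t_j|c_j|^2+\sum t_w|c_w|^2 .
\]
So the points are affinely independent, and there are \(n+1\) of them. By Lemma \ref{lem:three}, after rescaling the inner product, the difference of two points has weight \(\mu+\mu'\), where \(\mu,\mu'\) are the reciprocals of their numbers \(t\). This is \eqref{eq:monomial} with \(r=1\).
\end{proof}

\section{Proof of Theorem \ref{thm:main} (i)}\label{sec:high}
We construct vectors \(f_j\) as in Proposition \ref{prop:braid}. The key step is Lemma \ref{lem:two}, which improves the rough bound of Lemma \ref{lem:fifteen} to the sharp one.

\subsection{Orthogonal neighbours.}

\begin{lemma}\label{lem:fifteen}
If \(e_1,\dots,e_s\) are pairwise orthogonal roots and a root \(x\) is orthogonal to none of them, then \(s\leq15\).
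\end{lemma}

\begin{proof}
Assume \(s\geq2\). The roots in the span of \(x,e_1,\dots,e_s\) form an irreducible system. So we may assume that this span is \(V\), and then \(n\geq s\). Let \(F\) be the set of roots that are orthogonal to no \(e_i\) and span \(V\) together with the \(e_i\). It contains \(x\), and for each \(i\) it is a union of \(e_i\)-strings.

We claim that \(d(x')\geq|R|/2\) for all \(x'\in F\). Let \(R_i\) be the set of roots in \(N(e_i)\setminus\{e_i\}\) that are orthogonal to \(e_1,\dots,e_{i-1}\). It is a union of \(e_i\)-strings, so by Lemma \ref{lem:string} at least half of it lies in \(N(x')\). The sets \(R_i\) are disjoint. A root outside them is either one of the \(e_i\) or orthogonal to all of them, and in both cases it lies in \(N(x')\). The claim follows.

Now let \(y\) be any root. If \(y\perp x\), then \(y\sim e_i\) for some \(i\), and the \(e_i\)-string through \(x\) contains a root not orthogonal to \(y\). So in all cases \(y\sim x'\) for some \(x'\in F\). By Lemma \ref{lem:string}, \(d(y)\geq d(x')/2\geq|R|/4\). Comparing with \eqref{eq:density} gives \(n<16\).
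\end{proof}

\subsection{Roots in general position.}
For the rest of this section \(n\geq272\) and \(T=\{1,\dots,23\}\).

\begin{lemma}\label{lem:star}
There are pairwise orthogonal roots \(e_0,e_1,\dots,e_{23}\) and roots \(y_j\), \(j\in T\), such that \(y_j\sim e_0\), \(y_j\sim e_j\), and \(y_j\perp e_k\) for all \(k\in T\setminus\{j\}\).
\end{lemma}

\begin{proof}
Put \(\eta=4/n\). Let \(e_0\) be a root for which \(\delta=d(e_0)\) is minimal, and let \(O=R\setminus N(e_0)\). By \eqref{eq:density}, \(\delta<\eta|R|\) and \(|O|>(1-\eta)|R|\). For each \(e\in O\), use Lemma \ref{lem:diameter} to choose a root \(y(e)\) orthogonal neither to \(e_0\) nor to \(e\). By Lemma \ref{lem:string}, at least half of \(N(y(e))\) lies in \(N(e_0)\). Hence \(|N(y(e))\cap O|\leq\delta\).

Join two distinct elements \(e,e'\) of \(O\) if \(e\sim e'\), or \(y(e)\sim e'\), or \(y(e')\sim e\). In this graph
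\[
\sum_{e\in O}(\deg e+1)\leq\sum_{e\in O}d(e)+2\delta|O|<3\eta|R|^2 .
\]
By Tur\'an's theorem there is an independent set of size at least
\[
\frac{|O|^2}{\sum(\deg e+1)}>\frac{(1-\eta)^2}{3\eta}>\frac{n-8}{12}\geq22 .
\]
Take \(e_1,\dots,e_{23}\) in this set and put \(y_j=y(e_j)\).
\end{proof}

\subsection{Supports.}
Define the \emph{support} of a root \(x\) to be \(S(x)=\{j\in T:x\sim e_j\}\). A third root \(z\) of \(x\) and \(y\) satisfies
\begin{equation}\label{eq:elim}
S(x)\,\triangle\,S(y)\subset S(z)\subset S(x)\cup S(y),
\end{equation}
where \(\triangle\) is the symmetric difference.

\begin{lemma}\label{lem:elim}
Suppose that \(S(x)\neq S(y)\), and that \(x\sim e_i\) and \(y\sim e_i\) for some \(0\leq i\leq23\). Then some root \(z\) satisfies \eqref{eq:elim}.
\end{lemma}

\begin{proof}
If \(x\sim y\), take a third root. Otherwise \(x\neq e_i\). The \(e_i\)-string through \(x\) consists of roots with support \(S(x)\), and by Lemma \ref{lem:string} one of them is not orthogonal to \(y\). Use it in place of \(x\).
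\end{proof}

\begin{lemma}\label{lem:two}
Every two-element subset of \(T\) is a support, and no support is larger.
\end{lemma}

\begin{proof}
Lemma \ref{lem:elim} applied to \(y_j\), \(y_k\) and \(i=0\) gives a root with support \(\{j,k\}\). Let \(\sigma\) be the largest size of a support. By Lemma \ref{lem:fifteen}, \(\sigma\leq15\).

Let \(S\) be a support of size \(\sigma\), and take \(j\in S\) and \(k\notin S\). Lemma \ref{lem:elim} applied to \(S\) and \(\{j,k\}\) gives a support that contains \((S\setminus\{j\})\cup\{k\}\). By maximality it equals this set. Repeating such exchanges, we see that every subset of \(T\) of size \(\sigma\) is a support.

Suppose that \(\sigma\geq3\) and put \(u=\lfloor\sigma/2\rfloor+1\). Then \(u<\sigma\) and \(\sigma+u\leq23\). So \(T\) contains two intersecting subsets of size \(\sigma\) whose symmetric difference has size \(2u>\sigma\). Lemma \ref{lem:elim} now gives a support of size greater than \(\sigma\), a contradiction.
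\end{proof}

Together with \eqref{eq:elim}, this has two consequences.
\begin{itemize}
\item[(S1)] If \(|S(x)\,\triangle\,S(y)|\geq3\), then \(x\perp y\).
\item[(S2)] Let \(x\sim y\), with \(S(x)=\{i,j\}\), \(S(y)=\{i,k\}\) and \(j\neq k\). Then their plane contains exactly one further root. It is the line of that plane orthogonal to \(e_i\), and its support is \(\{j,k\}\).
\end{itemize}

\begin{proof}[Proof of Theorem \ref{thm:main} \textup{(i)}]
Let \(I=T\setminus\{1\}\). For \(j\in I\) choose a root \(f_j\) with support \(\{1,j\}\). Moving along \(e_1\)-strings, we arrange that \(f_j\sim f_2\) for all \(j\). Scale these vectors so that \(\la f_j,e_1\ra=1\). Their supports show that they are linearly independent.

By (S2), for \(j\neq2\) the vector \(f_2-f_j\) is a root with support \(\{2,j\}\). By (S1) it is orthogonal to \(f_k\) for \(k\neq2,j\). Hence \(\la f_k,f_j\ra=\la f_k,f_2\ra\neq0\). Using (S2) again, every \(r_{jk}=f_j-f_k\) is a root with support \(\{j,k\}\).

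We check condition (a) of Proposition \ref{prop:braid}. Two of the coplanar roots \(r_{jk},r_{jl},r_{kl}\) must be non-orthogonal, so by (S2) their plane contains no other root. By Lemma \ref{lem:three}, \(\la r_{jk},r_{jl}\ra>0\). By (S1), \(r_{jk}\perp r_{lm}\) for distinct \(j,k,l,m\). This implies that \(t_j=\la r_{jk},r_{jl}\ra\) does not depend on \(k\) and \(l\), and that \(|r_{jk}|^2=t_j+t_k\). These inner products are those prescribed by (a).

We check condition (b). If \(S(x)\) is non-empty, then by (S1) we have \(x\perp r_{jk}\) for all \(j,k\notin S(x)\). Suppose that \(S(x)\) is empty and \(x\sim r_{jk}\) for some \(j,k\). A third root \(x+\tau r_{jk}\) has support \(\{j,k\}\). For \(l,m\notin\{j,k\}\), both this root and \(r_{jk}\) are orthogonal to \(r_{lm}\), and hence so is \(x\).

Proposition \ref{prop:braid} now shows that \(\nabla\) is monomial.
\end{proof}

\section{Proof of Theorem \ref{thm:main} (ii)}\label{sec:large}
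Suppose that there is no \(N_0\) as in (ii). By part (i), there are then a fixed \(n\geq4\) and a sequence \(R_k\) of non-monomial irreducible systems in the standard Hermitian space \(\C^n\) with \(|R_k|\to\infty\). We will find a basis as in Proposition \ref{prop:frame}.

\subsection{Heavy subspaces.}
Fix a non-principal ultrafilter on the indices \(k\) and pass to the ultraproduct. Thus in this section a root, a set of roots or a subspace means a sequence of such objects, and a statement holds if it holds for a set of indices in the ultrafilter. Limits, and the notation \(o(\cdot)\), refer to the ultrafilter. The results of Section \ref{sec:roots} apply termwise.

The \emph{mass} of a set of roots \(S\) is \(m(S)=\lim|S_k|/|R_k|\). Mass is finitely additive, and a single root has mass zero.

\begin{definition}
A set \(S\) of roots in a subspace \(X\) is a \emph{cloud} in \(X\) if \(m(S)>0\) and \(m(S\cap Y)=0\) for every proper subspace \(Y\subset X\). A subspace is \emph{heavy} if it has a cloud.
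\end{definition}

Heavy subspaces have dimension at least two. Every set \(S\) of positive mass contains a cloud: intersect it with a subspace \(X\) of minimal dimension such that \(m(S\cap X)>0\). For a cloud \(S\) in \(X\), the bound \(|S\cap Y|=o(|R|)\) is uniform in the proper subspace \(Y\), because we can choose the worst \(Y_k\) for each \(k\). In particular:
\begin{equation}\label{eq:uniform}
|S\cap y^\perp|=o(|R|)\quad\text{uniformly over the roots } y\notin X^\perp .
\end{equation}

\begin{lemma}\label{lem:spread}
Let \(X\) be heavy, and let \(y\) be a root that lies neither in \(X\) nor in \(X^\perp\). Then there is a heavy subspace \(Z\not\subset X\) with \(Z+y=X+y\). Moreover, as \(y\) varies, \(X+y\) takes only finitely many values.
\end{lemma}

\begin{proof}
Let \(S\) be a cloud in \(X\), and discard its elements orthogonal to \(y\), which have mass zero. For each \(x\in S\) choose a third root \(\phi(x)\) of \(x\) and \(y\). It lies in \((X+y)\setminus X\), and the projection \(X+y\to X\) with kernel \(y\) sends it back to \(x\). So \(\phi(S)\) has mass \(m(S)\). It therefore contains a cloud in some subspace \(Z\), with \(Z\subset X+y\) and \(Z\not\subset X\). The projection of \(Z\) contains a subset of \(S\) of positive mass, so it is all of \(X\). Hence \(Z+y=X+y\).

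For different subspaces \(X+y\) the sets \((X+y)\setminus X\) are disjoint. Each has mass at least \(m(S)\), so there are at most \(1/m(S)\) of them.
\end{proof}

\begin{lemma}\label{lem:meet}
If two heavy subspaces \(X,X'\) are not orthogonal, then
\[
\dim(X\cap X')\geq\max(\dim X,\dim X')-1 .
\]
\end{lemma}

\begin{proof}
Up to mass zero, a cloud in \(X'\) consists of roots outside \(X^\perp\). By Lemma \ref{lem:spread} these lie in finitely many subspaces that contain \(X\) and have dimension at most \(\dim X+1\). One of them meets the cloud in positive mass, and so contains \(X'\). Thus \(\dim(X\cap X')\geq\dim X'-1\). Now exchange \(X\) and \(X'\).
\end{proof}

\begin{lemma}\label{lem:orth}
If two heavy subspaces \(X,X'\) are orthogonal, then both are planes, and some heavy plane meets each of them in a line.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:diameter} there is a root \(y\) orthogonal to neither \(X\) nor \(X'\). Then \(y\notin X\). Let \(Z\) be given by Lemma \ref{lem:spread}, so that \(\dim Z\geq\dim X\). Since \((X+y)\cap X'^\perp=X\), the subspace \(Z\) is not orthogonal to \(X'\). But \(Z\cap X'\) lies in the line \((X+y)\cap X^\perp\). By Lemma \ref{lem:meet}, \(Z\) and \(X'\) are planes that meet in a line. Hence \(X\) is a plane too. Finally, \(X\) and \(Z\) are distinct planes in the three-dimensional space \(X+y\), so they meet in a line.
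\end{proof}

\subsection{An orthogonal pair.}
This is the one place where we need \(n\geq4\) rather than \(n\geq3\).

\begin{lemma}\label{lem:pair}
There are two orthogonal heavy subspaces.
\end{lemma}

\begin{proof}
Suppose not. We first show that only \(o(|R|^2)\) pairs of roots are orthogonal. Otherwise, for some \(\eta>0\), the roots that are orthogonal to at least \(\eta|R|\) others have positive mass. They contain a cloud \(S\) in a subspace \(X\). There are at least \(\eta|S||R|\) orthogonal pairs in \(S\times R\), so by \eqref{eq:uniform} the roots in \(X^\perp\) have positive mass. Then \(X^\perp\) contains a heavy subspace, contrary to our assumption.

It follows from (D1) that \(\sum_L|L|(|L|-1)=(1-o(1))|R|^2\), where the sum is over long planes. Subtracting this from twice \eqref{eq:count} gives
\[
0\leq\sum_L|L|(|L|-3)\leq\Bigl(\frac4n-1+o(1)\Bigr)|R|^2 .
\]
For \(n\geq5\) this is a contradiction. So \(n=4\), and
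\begin{equation}\label{eq:triples}
\text{all but \(o(|R|^2)\) pairs of roots span a plane with exactly three roots.}
\end{equation}
We exclude this by looking at the weights. Scale them so that \(a_0=|R|\). The total weight is then \(4|R|\), no weight exceeds \(|R|\), and \eqref{eq:weights} reads
\[
(k_x-1)a_x+w_x=2|R| .
\]
Let \(\lambda\) be the supremum of the real numbers \(c\) such that \(\{x:a_x\geq c\}\) has positive mass. By \eqref{eq:triples}, \(k_x\geq|R|/3\) outside a set of mass zero, so \(\lambda\leq7\).

Next we show that \(\lambda>0\). Take a cloud \(S\) in a subspace \(X\). By \eqref{eq:triples} no plane is heavy, so \(X^\perp\) contains at most one root. The number \(w_x\) is at most the total weight of the roots orthogonal to \(x\). By \eqref{eq:uniform}, its average over \(x\in S\) is therefore at most \((1+o(1))|R|\). Hence \(w_x\leq3|R|/2\) on a set of positive mass, and on this set \(a_x\geq1/2\).

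Partition \(\CP^3\) into finitely many pieces such that \(\tr(P_xP_y)\geq1/2\) for all \(x,y\) in the same piece. One piece contains a set \(S'\) of positive mass on which \(a_x\geq0.9\lambda\). Suppose that \(x,y\in S'\) span a plane with exactly three roots \(x,y,z\). By (D2), the trace-free part of \(a_zP_z\) on this plane is minus that of \(a_xP_x+a_yP_y\). Comparing norms,
\[
a_z^2=(a_x-a_y)^2+4a_xa_y\tr(P_xP_y)\geq1.62\,\lambda^2 .
\]
By \eqref{eq:triples}, for some \(x\in S'\) this applies to a set of roots \(y\) of positive mass. Different \(y\) give different \(z\). So \(\{z:a_z\geq1.2\lambda\}\) has positive mass, which contradicts the definition of \(\lambda\).
\end{proof}

\subsection{The frame.}
By Lemmas \ref{lem:orth} and \ref{lem:pair} there are two orthogonal heavy planes. A heavy subspace of dimension at least three would be orthogonal to neither, by Lemma \ref{lem:orth}. By Lemma \ref{lem:meet} it would have dimension three and contain both, which is impossible. So \emph{all heavy subspaces are planes, and any two of them are orthogonal or have non-zero intersection}.

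For two lines \(a,b\) we write \(ab\) for their span. A \emph{tetrahedron} is a set of four pairwise orthogonal lines such that the six planes they span are heavy. A \emph{vertex} is a line that belongs to some tetrahedron.

\begin{lemma}\label{lem:tetra}
Any two orthogonal heavy planes have the form \(ab\) and \(cd\) for a tetrahedron \(\{a,b,c,d\}\).
\end{lemma}

\begin{proof}
Call the planes \(X\) and \(X'\). By Lemma \ref{lem:orth} there is a heavy plane \(bc\) with \(b\subset X\) and \(c\subset X'\). Apply Lemma \ref{lem:spread} to \(X\) and a root \(y\) in \(bc\) other than \(b\) and \(c\). We get a heavy plane \(Z\subset X+c\) that is different from \(X\) and does not contain \(y\). It is not orthogonal to \(X'\), so it meets \(X'\), necessarily in \(c\). Thus \(Z=ac\) for a line \(a\subset X\) different from \(b\).

By symmetry there is a heavy plane \(bd\) with \(d\subset X'\) and \(d\neq c\). The planes \(ac\) and \(bd\) have zero intersection, so they are orthogonal. Hence \(a\perp b\) and \(c\perp d\). The same argument, starting from \(ac\) in place of \(bc\), shows that \(ad\) is heavy.
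\end{proof}

\begin{lemma}\label{lem:vertices}
Distinct vertices are orthogonal, and every heavy plane is spanned by two vertices.
\end{lemma}

\begin{proof}
Let \(\{a,b,c,d\}\) be a tetrahedron and \(Z\) a heavy plane. If \(Z\) is not orthogonal to \(a\), then it meets each of \(ab\), \(ac\) and \(ad\). Being a plane, it must then contain \(a\). So \emph{a heavy plane contains a given vertex or is orthogonal to it}.

A vertex \(a'\neq a\) lies outside one of \(ab\) and \(ac\), so it is orthogonal to \(a\). A heavy plane \(Z\) contains at most two of \(a,b,c,d\), so it is orthogonal to the heavy plane spanned by two of the others. By Lemma \ref{lem:tetra} it is spanned by two vertices.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} \textup{(ii)}]
Let \(y\) be a root that is not orthogonal to some vertex \(a\), and let \(\{a,b,c,d\}\) be a tetrahedron. By Lemmas \ref{lem:spread} and \ref{lem:vertices}, either \(y\) lies in \(ab\), or \(ab+y\) is spanned by \(a\), \(b\) and one more vertex. So \(y\) is a combination of at most three vertices, and if three are needed then they include \(a\) and \(b\). By the same argument they would also include \(c\) and \(d\), which is absurd. Hence \(y\) lies in the span of at most two vertices.

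By irreducibility, no root is orthogonal to all the vertices. So the vertices give an orthogonal basis in which every root has at most two non-zero coordinates. By Proposition \ref{prop:frame}, \(R_k\) is monomial for a set of indices in the ultrafilter. This is the desired contradiction.
\end{proof}

\section{Two arrangements in dimension three}\label{sec:exotic}
In this section we prove Theorem \ref{thm:exotic}. Both examples are obtained by adding roots to the Hesse configuration and rescaling the inner product in one direction. A rescaling of this kind also produces the deformed real systems \(G(3)\) and \(AB(4)\); see \cite{FV08}.

\subsection{The Hesse roots.}
Let \(\omega=\exp(2\pi i/3)\). The twelve Hesse roots are the coordinate vectors \(\eps_1,\eps_2,\eps_3\) and the nine vectors \((1,\omega^i,\omega^j)\). For the standard inner product they form four orthogonal frames, and unit roots from different frames satisfy \(|\la x,y\ra|^2=1/3\). Two roots from different frames span a plane that contains one root of each frame, and there are nine such planes. With equal weights this is the Dunkl system of the reflection group \(G_{25}\).

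We will use one computation repeatedly. Suppose that the roots in a plane are \(b\), with weight \(\beta\), and \(x_j=m+\rho_jb\) for \(1\leq j\leq l\), with weights \(\alpha|x_j|^2\). Suppose also that \(m\perp b\), that \(\sum\rho_j=0\), and that the \(|\rho_j|\) are equal. Then (D2) holds if and only if
\begin{equation}\label{eq:check}
\beta=l\alpha\,\bigl(|m|^2-|\rho_1b|^2\bigr).
\end{equation}

\subsection{Thirteen roots.}
Add the root \(u=(0,1,-1)/\sqrt2\). It is orthogonal to one root in each frame; call these four roots \emph{special}. The other eight unit roots \(x\) satisfy \(|\la x,u\ra|^2=1/2\). For \(1/3<c<1\) take the inner product with norm
\[
|v|_c^2=|v|^2+(c-1)|\la v,u\ra|^2 .
\]
Give weight \(3c-1\) to the special roots, \(1+c\) to the other eight Hesse roots, and \(2-2c\) to \(u\). The eight unit roots have \(|x|_c^2=(1+c)/2\), so \(\alpha=2\). The planes with at least two roots are the following.
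\begin{itemize}
\item The plane \(u^\perp\) contains the four special roots. Its inner product is unchanged and the weights are equal, so (D2) holds.
\item Each of the other eight Hesse planes contains one special root \(b\) and three roots \(m+\rho_jb\), where \(\sum\rho_j=0\) by (D2) for \(G_{25}\). Here \(|\rho_jb|_c^2=1/3\) and \(|m|_c^2=2/3+(c-1)/2\). Equation \eqref{eq:check} gives \(\beta=3c-1\).
\item In each frame, the two non-special roots are \((v\pm u)/\sqrt2\) for a unit vector \(v\perp u\). They span a plane with three roots, the third being \(u\). Equation \eqref{eq:check} gives \(\beta=4(1/2-c/2)=2-2c\).
\item The twelve remaining pairs consist of a special root together with \(u\) or with a root of the same frame. They stay orthogonal for every \(c\).
\end{itemize}
These planes account for \(6+48+12+12=\binom{13}{2}\) pairs. Hence (D1) and (D2) hold.

\subsection{Fifteen roots.}
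This time add the three roots \((0,1,-\omega^j)\). For \(1<c<2\) take the norm \(c|v_1|^2+|v_2|^2+|v_3|^2\) and the weights
\[
\begin{array}{c|cccc}
\text{root}&(1,\omega^i,\omega^j)&\eps_2,\ \eps_3&\eps_1&(0,1,-\omega^j)\\ \hline
\text{weight}&c+2&3c&6-3c&2c-2
\end{array}
\]
so that \(\alpha=1\). The planes with at least two roots are the following.
\begin{itemize}
\item The plane \(\{v_1=0\}\) contains five roots, and (D2) holds by symmetry.
\item Six Hesse planes pass through \(\eps_2\) or \(\eps_3\). Equation \eqref{eq:check} gives \(\beta=3((c+1)-1)=3c\).
\item Three Hesse planes pass through \(\eps_1\). Equation \eqref{eq:check} gives \(\beta=3(2-c)\).
\item Nine planes contain a root \((0,1,-\omega^j)\) and two Hesse roots exchanged by the reflection in it. An example is \((0,1,-1)\), \((1,1,\omega)\), \((1,\omega,1)\). Equation \eqref{eq:check} gives \(\beta=2((c+\tfrac12)-\tfrac32)=2c-2\).
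\item The fourteen remaining pairs are orthogonal. They consist of \(\eps_1\) with a root in \(\{v_1=0\}\), or of \((0,1,-\omega^j)\) with one of the three roots \((1,\omega^i,\omega^{i+j})\).
\end{itemize}
These planes account for \(10+36+18+27+14=\binom{15}{2}\) pairs. Hence (D1) and (D2) hold.

\begin{proof}[Proof of Theorem \ref{thm:exotic}]
In each example the linear type of the arrangement does not depend on \(c\). Varying \(c\) and scaling all the weights gives a two-dimensional cone of irreducible Dunkl connections.

It remains to compare with the irreducible three-dimensional restrictions of reflection arrangements, among which we count the reflection arrangements in \(\C^3\) themselves. We use their description in \cite[Chapter 6 and Appendix C]{OT}.

Those of real reflection groups are defined over \(\R\). Ours are not, since they contain four coplanar roots with non-real cross-ratio. Those of the groups \(G(r,p,n)\) have the form \eqref{eq:monomial}, so they have at most three planes with four or more roots. Ours have at least nine. For the remaining groups the numbers of hyperplanes are
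\[
\begin{array}{ccccccccc}
G_{24}&G_{25}&G_{26}&G_{27}&G_{29}&G_{31}&G_{32}&G_{33}&G_{34}\\ \hline
21&12&21&45&21&31&21&14,\,17&21,\,25,\,30,\,33
\end{array}
\]
and neither \(13\) nor \(15\) occurs.
\end{proof}

\appendix
\section{Appendix: the Hirzebruch quadratic form}\label{sec:app}
The material here is due to de Borbon and Panov \cite{dBP24,dBP26}; we include the short argument for completeness. For \(b\in\R^R\) write \(b(L)=\sum_{x\in L}b_x\) and \(b(R)=\sum_xb_x\). Up to a positive factor, their Hirzebruch quadratic form is
\[
q(b)=\frac12\sum_{L\text{ long}}b(L)^2-\sum_x(k_x-1)b_x^2-\frac{b(R)^2}{n} .
\]

Suppose that all the \(b_x\) are positive, and take any inner product on \(V\). Put \(E=\sum b_xP_x\) and \(E_L=\sum_{x\in L}b_xP_x\). Then
\[
\tr E^2=\sum_xb_x^2+\sum_{|L|\geq2}\Bigl(\tr E_L^2-\sum_{x\in L}b_x^2\Bigr).
\]
A plane with two roots contributes a non-negative term, which vanishes exactly when (D1) holds. For a long plane \(\tr E_L^2\geq b(L)^2/2\), with equality exactly when (D2) holds. If \(E\) is a scalar, then \(\tr E^2=b(R)^2/n\). We conclude:
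\begin{equation}\label{eq:q}
\text{if \(E\) is a scalar, then \(q(b)\leq0\), with equality iff (D1) and (D2) hold.}
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:count}]
By Lemma \ref{lem:weights} and \eqref{eq:q}, \(q(a)=0\). For a trace-free Hermitian operator \(\xi\), let \(\Phi(b,\xi)\) be the trace-free part of \(\sum b_xP_{\exp(\xi)x}\). Then \(\Phi(a,0)=0\). Taking unit vectors for the roots, the derivative in \(\xi\) at \((a,0)\) satisfies
\[
\tr\bigl(\xi\,D\Phi(\xi)\bigr)=2\sum_xa_x\bigl(|\xi x|^2-\la\xi x,x\ra^2\bigr).
\]
This vanishes only if every root is an eigenvector of \(\xi\), which by irreducibility forces \(\xi=0\). So the derivative is invertible. By the implicit function theorem, for every \(b\) near \(a\) there is an inner product for which \(E\) is a scalar. Hence \(q\leq0\) near \(a\), by \eqref{eq:q}.

A quadratic form with a local maximum is negative semidefinite. In particular \(q(1,\dots,1)\leq0\). Since \(\sum_xk_x=\sum_L|L|\), this is \eqref{eq:count}.
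\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:PK}]
By \cite[Theorem 1.1]{dBP25}, the existence of the metric implies three conditions. First, \(\sum a_H=n\). Second, for every non-zero proper intersection of hyperplanes, the total weight of the hyperplanes containing it is less than its codimension. Third, \(q(a)=0\).

The first two conditions say that the weighted arrangement is stable. It is therefore irreducible, and the Kempf--Ness theorem gives an inner product for which \(\sum a_HP_H\) is a scalar. By \eqref{eq:q} the weights define a Dunkl connection, and Theorem \ref{thm:main} applies.
\end{proof}

\end{document}
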